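\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\CV{\mathcal{V}}
\newcommand\CP{\mathcal{P}}
\newcommand\CD{\mathcal{D}}
\newcommand\dd{\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Pauli Operators in Strong Magnetic Fields]{Pauli Operators in Strong Magnetic Fields:\\
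Lieb--Thirring Inequalities and the Uniform Semiclassical Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a magnetic field on $\BR^3$, let $D$ be its Dirac operator, and let $V\geq0$. We prove that the sum of the absolute values of the negative eigenvalues of the Pauli operator $D^2-V$ is at most a constant times
$\int V^{5/2}+\int|B|V^{3/2}+\|\nabla B\|_p\|V\|_{p'}$, for every $1<p\leq\infty$. The bound is linear in the field, which is optimal, and it uses one derivative, as scaling requires. Earlier bounds with linear growth required pointwise control of at least four derivatives.

We also extend the semiclassical formula of Lieb, Solovej and Yngvason to fields of variable strength and direction, uniformly in the size of the field. Both results come from a method that Tsai introduced for Dirac operators on contact three manifolds.
\end{abstract}

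\maketitle

\section{Introduction}

The theory of atoms in strong magnetic fields rests on two facts about the Pauli operator: a Lieb--Thirring inequality, and a semiclassical formula that is uniform in the field strength. Lieb, Solovej and Yngvason \cite{LSY} proved both for constant fields. When the field lines bend, the Dirac operator can have a kernel, and both problems turn on counting its states of very low energy. Tsai \cite{Ts} carried out such a count on contact three manifolds in order to estimate a spectral flow. This paper applies his idea to the Pauli operator.

\subsection{The Pauli operator in three dimensions}
Suppose that $A\in L^2_{\rm loc}(\BR^3;\BR^3)$, and let $B=\curl A$. Write $\Pi=-i\nabla-A$, and let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. The Dirac operator $D=D_A=\sigma\cdot\Pi$ acts on $\BC^2$-valued functions. Its square is the \emph{Pauli operator},
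\begin{equation}\label{weitz}
D^2=\Pi^2-\sigma\cdot B .
\end{equation}
For a real, locally integrable $V$, put
\begin{equation}\label{defS}
S(A,V)=\sup\sum_i\Big(\int V|u_i|^2-\|D_Au_i\|^2\Big).
\end{equation}
The supremum runs over finite, possibly empty, orthonormal families in $C_c^\infty(\BR^3;\BC^2)$. When $D_A^2-V$ is defined as a form sum, $S(A,V)=\Tr(D_A^2-V)_-$ is the sum of the absolute values of its negative eigenvalues.

The semiclassical problem concerns $h^2D_{rA}^2-V$, where $h>0$ is small and $r\geq0$ is arbitrary. Set
\[
S_h(r,V)=h^2S(rA,h^{-2}V),\qquad \mu=rh^2 .
\]
For a constant field of strength $b$, the number of states per unit volume with $|D|\leq\lambda$ is
\[
n(b,\lambda)=\frac{b}{2\pi^2}\Big(\lambda+2\sum_{k\geq1}(\lambda^2-2kb)_+^{1/2}\Big),\qquad n(0,\lambda)=\frac{\lambda^3}{3\pi^2}.
\]
Let $\CP(b,v)=\int_0^{v_+}n(b,\sqrt E)\,\dd E$.

\begin{thmA}[\cite{LSY}]
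Suppose that $B$ is constant and $0\leq V\in L^{3/2}\cap L^{5/2}$. Then
\begin{equation}\label{LSYineq}
S(A,V)\leq c\int V^{5/2}+c\int|B|V^{3/2}
\end{equation}
for a universal constant $c$, and
\begin{equation}\label{scl}
\lim_{h\to0}\ \sup_{r\geq0}\ \frac1{1+\mu}\Big|h^3S_h(r,V)-\int\CP(\mu|B|,V)\Big|=0 .
\end{equation}
\end{thmA}

\subsection{Non-constant fields}
Loss and Yau \cite{LY} found a smooth, decaying field for which $\ker D_A\neq0$. For this field and a positive $V$, the quantity $S(A,\epsilon V)$ is at least of order $\epsilon$. Hence \eqref{LSYineq} fails in general, and a third term, linear in $V$, is needed. Erd\H{o}s \cite{E} began the study of such inequalities for non-constant fields. The known third terms can be compared by their growth when $B$ is replaced by $rB$ and $r\to\infty$.
\begin{itemize}
\item The growth is $r^{3/2}$ in the inequalities of Lieb, Loss and Solovej \cite{LLS}, Sobolev \cite{So1}, Bugliaro et al.\ \cite{BFFGS} and Shen \cite{Sh}. These use no derivative of $B$.
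\item It is $r^{17/12}$ in the work of Bugliaro, Fefferman and Graf \cite{BFG}, which uses local $L^2$-norms of $\nabla B$.
\item It is $r^{5/4}$ in the work of Erd\H{o}s and Solovej \cite{ES1}, which uses pointwise bounds on $B$ and $\nabla B$.
\item Erd\H{o}s and Solovej \cite{ES3,ES4} later reached the optimal growth $r$. The third term in \cite{ES3} is $\int(|B|+L^{-2})L^{-1}V$, where the length $L(x)$ is built from pointwise bounds on four derivatives of the field.
\end{itemize}
The semiclassical formula was extended to fields of variable direction by Erd\H{o}s and Solovej \cite{ES2} and by Sobolev \cite{So2}, under an upper bound on $r$ in terms of $h$. The range covered is at most $r=o(h^{-4})$, where an error of size $r^{5/4}$ is negligible. The inequality of \cite{ES3} gives an a priori bound for all $r$, but we know of no published proof of \eqref{scl} itself, even for smooth fields. To our knowledge, the following have remained open.

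\begin{ques}
Let $B$ be a field of variable strength and direction.
\begin{enumerate}
\item[(i)] Is there a Lieb--Thirring inequality that is linear in $B$ and uses only one derivative of $B$, for instance in $L^2$?
\item[(ii)] Does \eqref{scl} hold with no restriction on $r$?
\end{enumerate}
\end{ques}

\subsection{Main results}
We answer both questions affirmatively. Denote by $N_s(x)$ the closed ball of radius $s$ about $x$, and by $p'$ the exponent conjugate to $p$. Call $L>0$ a \emph{coherence length} at $x$ if
\begin{equation}\label{coh}
|B-B(x)|\leq\tfrac14|B(x)|+L^{-2}\quad\text{on }N_L(x).
\end{equation}
A continuous field has a coherence length at every point.

\begin{thmB}
There are a universal constant $c$, and constants $c(p)$ for $1<p\leq\infty$, such that the following hold for all $A\in L^2_{\rm loc}$ and $V\geq0$.
\begin{enumerate}
\item[(i)] If $\nabla B\in L^p$, then
\[
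S(A,V)\leq c\int V^{5/2}+c\int|B|V^{3/2}+c(p)\,\|\nabla B\|_p\,\|V\|_{p'} .
\]
\item[(ii)] If $B$ is continuous and $L(x)$ is a measurable choice of coherence length, then
\[
S(A,V)\leq c\int V^{5/2}+c\int|B|V^{3/2}+c\int(|B|+L^{-2})L^{-1}V .
\]
\end{enumerate}
\end{thmB}

For $\nabla B\in L^2$, assertion (i) lowers the exponent $17/12$ to $1$. Assertion (ii) has the form of the inequality of \cite{ES3}, with no derivative in the definition of $L$.

\begin{thmC}
Suppose that $A$ and $B$ are continuous, and that $V\in L^{5/2}$ is real. Assume one of the following.
\begin{enumerate}
\item[(a)] $|B||V|^{3/2}\in L^1$, and $\nabla B\in L^p$ and $V\in L^{p'}$ for some $1<p\leq\infty$.
\item[(b)] $V$ has compact support, and $B$ has no zero on that support.
\end{enumerate}
Then \eqref{scl} holds.
\end{thmC}

Every continuous divergence-free field has a continuous potential, so the assumption on $A$ is only a choice of gauge. Case (a) allows $B$ to have an arbitrary zero set. Case (b) asks for no regularity beyond continuity.

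The main ingredient is a pointwise estimate on states of low energy. For smooth $A$, the operator $D$ is essentially self-adjoint on $C_c^\infty$. Let $\CV(\lambda)$ be its spectral subspace for $[-\lambda,\lambda]$. By elliptic regularity, its elements are smooth. The \emph{spectral density} is $\rho_\lambda=\sum_i|\psi_i|^2$, where $\{\psi_i\}$ is any orthonormal basis of $\CV(\lambda)$.

\begin{thmD}[Theorem \ref{density}(ii)]
Suppose that $A$ is smooth and $\nabla B\in L^p\cap L^\infty$, where $1<p\leq\infty$. There is a function $G\geq0$ with $\|G\|_p\leq c(p)\|\nabla B\|_p$ such that
\[
\rho_\lambda\leq c\,(\lambda^3+|B|\lambda+G)\qquad\text{for all }\lambda>0 .
\]
\end{thmD}

\subsection{Zero modes and sharpness}
Letting $\lambda\to0$ in Theorem D bounds the $L^p$-norm of the density of zero modes by a multiple of $\|\nabla B\|_p$.

None of the three terms in Theorem B(i) can be omitted. The first two are needed for constant fields, and the third for the Loss--Yau field. Theorem C shows that the growth in the field cannot be slower than linear. Finally, replace $(B,V)$ by $(s^2B(s\,\cdot),s^2V(s\,\cdot))$. This multiplies $S$ and the first two terms by $s^2$, and it multiplies $\|\nabla^aB\|_p\|V\|_{p'}$ by $s^{1+a}$. Thus $a=1$ is the only possible order for a third term of this form. We do not know whether Theorem B(i) holds for $p=1$, and we make no claim about best constants.

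\begin{rmk}
The letter $C$ denotes a constant that may change from line to line. In \S\ref{sec_basic} and \S\ref{sec_density} it is universal unless a subscript indicates otherwise. Unmarked norms are $L^2$-norms.
\end{rmk}

\subsection{Contents of this paper}
The proof of the sup-norm estimate in \cite[\S3]{Ts} has three parts. A low energy spinor has a small component with spin opposite to the field. The Dirac equation then keeps the other component from concentrating on a disk transverse to the field. Finally, a local estimate at the magnetic length turns this into a pointwise bound.

\S\ref{sec_basic} proves versions of these three facts that need very little regularity. We split the spinor along a fixed direction, so that the field is never differentiated. A mean value inequality takes the place of Tsai's Cauchy integral formula.

\S\ref{sec_density} proves Theorems B and D. When $p\leq3$, the field may reverse its direction on small sets, and these can carry current backwards through every transverse plane. The new step is to cut holes in the planes and to estimate the resulting error in trace norm. This bounds the excess density where the field is regular by the density where it is not.

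\S\ref{sec_scl} proves Theorem C. As in \cite[Corollary 3.4]{Ts}, low eigenvalues move at an almost constant speed along a suitable path of connections, so the spectral flow counts them.

\section{Some Basic Estimates}\label{sec_basic}

In this section $A$ is smooth. The spectral theorem gives
\begin{equation}\label{powers}
\|D^k\psi\|\leq\lambda^k\|\psi\|\qquad\text{for }\psi\in\CV(\lambda).
\end{equation}
The number $\rho_\lambda(x)$ is the squared Hilbert--Schmidt norm of the evaluation map $\CV(\lambda)\to\BC^2$ at $x$. Hence it increases with $\lambda$, and
\begin{equation}\label{HS}
\rho_\lambda(x)\leq2\sup\{|\psi(x)|^2:\psi\in\CV(\lambda),\ \|\psi\|\leq1\}.
\end{equation}
The substitution $x=x_0+\ell y$ replaces $B$, $\nabla B$, $\lambda$ and $\rho_\lambda$ by $\ell^2B$, $\ell^3\nabla B$, $\ell\lambda$ and $\ell^3\rho_\lambda$. We refer to this as taking $\ell$ as the unit of length.

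\subsection{The direction of the current}
The \emph{current} of a spinor $\psi$ is the vector field $j(\psi)=\langle\psi,\sigma\psi\rangle$. It satisfies $|j(\psi)|=|\psi|^2$. The first lemma says that at low energy the current runs along the field. This is the one-way motion in the lowest Landau level that is familiar in physics \cite{NN}.

\begin{lem}\label{polar}
Let $e$ be a unit vector, $b>0$ and $\epsilon\geq0$. Suppose that $v$ is a compactly supported Lipschitz spinor, and that $|B-be|\leq\epsilon b+U$ on its support, where $U\geq0$. Then
\[
\int j(v)\cdot e\ \geq\ (1-2\epsilon^2)\|v\|^2-\frac3b\|Dv\|^2-\frac4b\int U|v|^2 .
\]
The same is true on a flat torus, with $D$ twisted by a Hermitian line bundle.
\end{lem}

\begin{proof}
Let $\beta=\frac12(1-\sigma\cdot e)v$. Then $j(v)\cdot e=|v|^2-2|\beta|^2$. The projection $\frac12(1-\sigma\cdot e)$ is constant, so it commutes with $\Pi$. By \eqref{weitz},
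\[
\langle Dv,D\beta\rangle=\|\Pi\beta\|^2+b\|\beta\|^2-\langle\sigma\cdot(B-be)v,\beta\rangle .
\]
Since $|D\beta|\leq\sqrt3\,|\Pi\beta|$, the left side has modulus at most $\frac34\|Dv\|^2+\|\Pi\beta\|^2$. The last term has modulus at most $\frac12\epsilon^2b\|v\|^2+\frac12b\|\beta\|^2+\int U|v|^2$. Therefore
\[
\tfrac12b\|\beta\|^2\leq\tfrac34\|Dv\|^2+\tfrac12\epsilon^2b\|v\|^2+\int U|v|^2 .
\]
Multiply by $4/b$.
\end{proof}

\subsection{The flux through a plane}
Write $z$ for the third coordinate. The next lemma is the flat counterpart of the computation in \cite[\S3.4]{Ts}.

\begin{lem}\label{flux}
Suppose that $\psi$ is smooth and that $\theta\geq0$ is Lipschitz, with compact support in $\BR^2\times I$ for an interval $I$. Then, for any continuous $w=w(z)\geq0$,
\[
\Big|\int w\,\theta\,j_3(\psi)\Big|\leq\Big(\int_Iw\,\dd z\Big)\int\big(|\nabla\theta||\psi|^2+2\theta|\psi||D\psi|\big).
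\]
\end{lem}

\begin{proof}
We have $\dv j(\psi)=2\operatorname{Re}\langle\psi,iD\psi\rangle$. Apply the divergence theorem to $\theta j(\psi)$ on $\{z\leq z_0\}$. It bounds the integral of $\theta j_3(\psi)$ over $\{z=z_0\}$ by the second factor on the right. This integral vanishes for $z_0\notin I$. Now integrate against $w(z_0)\,\dd z_0$.
\end{proof}

\subsection{A mean value inequality}
The following is a subsolution estimate of the kind studied in \cite{AS}. We include the proof.

\begin{lem}\label{mean}
There is a universal $\epsilon_0>0$ with the following property. Suppose that $|B|\leq K+U$ on $N_4(x)$, where $K\geq0$ is a constant, $U\geq0$ and $\|U\|_{W^{1,1}(N_4(x))}\leq\epsilon_0$. Then every smooth spinor satisfies
\[
|\psi(x)|^2\leq C_K\int_{N_1(x)}\big(|\psi|^2+|D^2\psi|^2\big).
\]
\end{lem}

\begin{proof}
Let $f=|\psi|$. Kato's inequality and \eqref{weitz} give $-\Delta f\leq|B|f+|D^2\psi|$ as distributions. Hence, whenever $N_s(y)\subset N_1(x)$,
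\begin{equation}\label{subh}
f(y)\leq\frac1{|N_s(y)|}\int_{N_s(y)}f+\frac1{4\pi}\int_{N_s(y)}\frac{|B|f+|D^2\psi|}{|y-y'|}\,\dd y' .
\end{equation}
The identity $\dv(y/|y|)=2/|y|$ gives Hardy's inequality $\int|g(y')||y-y'|^{-1}\dd y'\leq\frac12\int|\nabla g|$ for compactly supported $g$. Apply it to $U$ times a cut-off function. If $\epsilon_0$ is small, then
\[
\frac1{4\pi}\int_{N_1(x)}\frac{U(y')}{|y-y'|}\,\dd y'\leq\frac1{16}\qquad\text{for every }y .
\]

We may assume that $f(x)>0$. Let $y$ maximize $(1-|y-x|)^{3/2}f(y)$ on $N_1(x)$, and put $t=1-|y-x|$. Take $s=\kappa t$, where $\kappa\in(0,\frac12]$ depends only on $K$ and $K\kappa^2/2\leq\frac1{16}$. On $N_s(y)$ we have $f\leq2^{3/2}f(y)\leq3f(y)$. By \eqref{subh} and the Cauchy--Schwarz inequality,
\[
f(y)\leq Cs^{-3/2}\|\psi\|_{L^2(N_1(x))}+C\|D^2\psi\|_{L^2(N_1(x))}+\tfrac38f(y).
\]
Since $f(x)\leq t^{3/2}f(y)$, the lemma follows.
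\end{proof}

\section{Pointwise Estimate on the Spectral Density}\label{sec_density}

\begin{thm}\label{density}
There is a universal constant $c$ such that the following holds for smooth $A$. The inequality
\begin{equation}\label{dens}
\rho_\lambda(x)\leq c\,\big(\lambda^3+|B(x)|\lambda+G(x)\big)\qquad\text{for all }\lambda>0
\end{equation}
is valid with either of these choices of $G$.
\begin{enumerate}
\item[(i)] $G(x)=(|B(x)|+L^{-2})L^{-1}$, where $L$ is any coherence length at $x$. This also holds on a flat torus, with $D$ twisted by a line bundle, provided that $N_L(x)$ is embedded.
\item[(ii)] A function $G\geq0$ with $\|G\|_p\leq c(p)\|\nabla B\|_p$, provided that $1<p\leq\infty$ and $\nabla B\in L^p\cap L^\infty$.
\end{enumerate}
\end{thm}

We first deduce Theorem B. The proof of Theorem \ref{density} occupies the remaining subsections.

\subsection{The Lieb--Thirring inequalities}

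\begin{proof}[Proof of Theorem B]
(\emph{Step 1: smooth fields})\; We use Rumin's argument \cite{R}. Let $A$ be smooth, and let $P_\lambda$ be the orthogonal projection onto $\CV(\lambda)$. Let $\{u_i\}$ be as in \eqref{defS}, and put $\varrho=\sum|u_i|^2$. Bessel's inequality gives $\sum|P_\lambda u_i|^2\leq\rho_\lambda$ pointwise, and so $\sum|(1-P_\lambda)u_i|^2\geq\frac12\varrho-\rho_\lambda$. By the spectral theorem,
\begin{align*}
\sum_i\|Du_i\|^2&=\int_{\BR^3}\int_0^\infty\sum_i|(1-P_\lambda)u_i|^2\,2\lambda\,\dd\lambda\,\dd x\\
&\geq\int_{\BR^3}\int_0^{\sqrt{2V(x)}}\big(\tfrac12\varrho-\rho_\lambda\big)\,2\lambda\,\dd\lambda\,\dd x .
\end{align*}
Consequently, \eqref{dens} implies that
\[
S(A,V)\leq2\int V(x)\,\rho_{\sqrt{2V(x)}}(x)\,\dd x\leq C\int\big(V^{5/2}+|B|V^{3/2}+GV\big).
\]
For assertion (i), apply H\"older's inequality to the last term.

\smallskip
(\emph{Step 2: approximation})\; By monotone convergence in \eqref{defS}, we may assume that $V$ is bounded and compactly supported. In assertion (ii), we may also assume that $L$ is bounded on $\{V>0\}$. Let $A_\epsilon$ be a mollification of $A$, and $B_\epsilon$ its field. Since $D_{A_\epsilon}u\to D_Au$ in $L^2$ for $u\in C_c^\infty$, we have $S(A,V)\leq\liminf S(A_\epsilon,V)$.

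In assertion (i), $B_\epsilon\to B$ in $L^1_{\rm loc}$. Also $\nabla B_\epsilon$ is bounded, and $\|\nabla B_\epsilon\|_p\leq\|\nabla B\|_p$. In assertion (ii), $B_\epsilon\to B$ locally uniformly. For small $\epsilon$, therefore, $L(x)/2$ is a coherence length of $B_\epsilon$ at every point of $\{V>0\}$. In both cases we apply Step 1 to $A_\epsilon$ and let $\epsilon\to0$.
\end{proof}

\subsection{Transverse planes with holes}
In the next proposition the unit of length is the magnetic length, and $N_s=N_s(0)$. The field is controlled only near a closed set $F$.

\begin{prop}\label{holes}
There are universal constants $\epsilon_1\in(0,\epsilon_0]$ and $c_1$ with the following property. Let $e$ be a unit vector, $R\geq4$ and $R^{-1}\leq\lambda\leq1$. Let $F$ be a closed set containing $0$. Suppose that for each $x\in F\cap N_{3R}$ there is $U_x\geq0$ such that
\begin{equation}\label{hyp}
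|B-e|\leq\tfrac12+U_x\ \text{ on }N_4(x),\qquad\|U_x\|_{W^{1,1}(N_4(x))}\leq\epsilon_1 .
\end{equation}
Then
\[
\int_{F\cap N_R}(\rho_\lambda-c_1\lambda)_+\leq c_1\int_{N_{2R}\setminus F}\rho_\lambda .
\]
\end{prop}

\begin{proof}
After a rotation, $e$ is the third coordinate vector. Put $\Omega=N_{2R}\setminus F$ and $d=\dist(\cdot,F)$, and let $\chi=\min\{1,(2-d)_+\}$. Choose $\eta$ with values in $[0,1]$ that equals $1$ on $N_{R+1}$, is supported in $N_{2R}$, and has $|\nabla\eta|\leq C/R$. For $k\in\BZ$, let $w_k=e^{-|z-k|/4}$. Throughout, $\psi\in\CV(\lambda)$.

\smallskip
(\emph{Step 1: the current bounds the mass near $F$})\; Let $v=w_k^{1/2}\chi\eta\psi$ and $U=(|B-e|-\frac12)_+$. A unit lattice cube that meets $\supp v$ lies in $N_4(x)$ for some $x\in F\cap N_{3R}$. By \eqref{hyp} and the embedding $W^{1,1}\subset L^{3/2}$, the $L^{3/2}$-norm of $U$ on this cube is at most $C\epsilon_1$.

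On each such cube, use H\"older's inequality, the embedding $H^1\subset L^6$, and the diamagnetic inequality $|\nabla|v||\leq|\Pi v|$. Summing over the cubes gives
\[
\int U|v|^2\leq C\epsilon_1\big(\|\Pi v\|^2+\|v\|^2\big).
\]
By \eqref{weitz}, $\|\Pi v\|^2\leq\|Dv\|^2+\frac32\|v\|^2+\int U|v|^2$. Fix $\epsilon_1$ so small that these two inequalities imply $4\int U|v|^2\leq\frac14\|v\|^2+\|Dv\|^2$. Lemma \ref{polar}, with $b=1$ and $\epsilon=\frac12$, now gives
\[
\tfrac14\|v\|^2\leq\int j_3(v)+4\|Dv\|^2 .
\]
Since $|Dv|\leq\frac18|v|+w_k^{1/2}|D(\chi\eta\psi)|$, it follows that
\[
\tfrac18\|v\|^2\leq\int j_3(v)+8\int w_k|D(\chi\eta\psi)|^2 .
\]
The gradient of $\chi$ is bounded by $1$ and vanishes near $F$. With \eqref{powers} and $R^{-1}\leq\lambda\leq1$, we obtain
\begin{equation}\label{step1}
\tfrac18\int w_k\chi^2\eta^2|\psi|^2\leq\int w_k\chi^2\eta^2j_3(\psi)+C\lambda\|\psi\|^2+C\int_\Omega w_k|\psi|^2 .
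\end{equation}

\smallskip
(\emph{Step 2: the flux through the holes})\; Take a Whitney partition of unity $\{\varphi_i\}$ of $\BR^3\setminus F$; see \cite[Chapter VI, \S1]{St}. Each $\varphi_i$ is supported in a cube $Q_i\subset\BR^3\setminus F$ of side $\ell_i$, on which $d$ is comparable to $\ell_i$. Moreover, $|\nabla\varphi_i|\leq C/\ell_i$, and the cubes have bounded overlap. Set $\theta_i=\varphi_i(1-\chi^2)\eta^2$, so that
\[
\chi^2\eta^2=\eta^2-\sum_i\theta_i,\qquad 0\leq\sum_i\theta_i\leq1 .
\]
If $\theta_i\neq0$, then $Q_i$ meets $\{d>1\}\cap N_{2R}$. As $0\in F$, this forces $C^{-1}\leq\ell_i\leq CR$, so the sum is finite. If $\nabla\chi\neq0$ somewhere on $Q_i$, then $\ell_i\leq C$. Hence $|\nabla\theta_i|\leq C/\ell_i$.

Let $a_{ik}$ be the integral of $w_k$ over the projection of $Q_i$ to the $z$-axis. Then $a_{ik}\leq8$ and $\sum_ka_{ik}\leq C\ell_i$. Apply Lemma \ref{flux} to $\eta^2$ and to each $\theta_i$, and use \eqref{powers}:
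\[
\Big|\int w_k\chi^2\eta^2j_3(\psi)\Big|\leq C\lambda\|\psi\|^2+C\sum_i\frac{a_{ik}}{\ell_i}\int_{Q_i\cap\Omega}|\psi|^2 .
\]
Together with \eqref{step1}, this gives functions $\omega_k\geq0$, independent of $\psi$, such that
\begin{equation}\label{step2}
\int w_k\chi^2\eta^2|\psi|^2\leq C\lambda\|\psi\|^2+\int\omega_k|\psi|^2,\qquad\sum_k\omega_k\leq C\,\mathbf 1_\Omega .
\end{equation}

\smallskip
(\emph{Step 3: take traces})\; Let $\CV$ be a finite dimensional subspace of $\CV(\lambda)$. Let $\rho\leq\rho_\lambda$ be the sum of $|\psi_i|^2$ over an orthonormal basis of $\CV$. For each closed unit lattice cube $q$ that meets $F\cap N_R$, choose a point $x_q$ maximizing $\rho$ on $q\cap F\cap N_R$. Let $\mathcal Q_k$ consist of those cubes that lie in $\{k\leq z\leq k+1\}$.

The balls $N_1(x_q)$ have bounded overlap. For $q\in\mathcal Q_k$, we have $\chi\eta=1$ and $w_k\geq e^{-1/2}$ on $N_1(x_q)$. Lemma \ref{mean}, \eqref{powers} and \eqref{step2} give a universal $c_2$ such that
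\begin{equation}\label{eval}
\sum_{q\in\mathcal Q_k}|\psi(x_q)|^2\leq c_2\lambda\|\psi\|^2+c_2\int\omega_k|\psi|^2 .
\end{equation}
Let $T:\CV\to\bigoplus_{q\in\mathcal Q_k}\BC^2$ be evaluation at these points. Then \eqref{eval} reads $T^*T\leq c_2\lambda+M$, where $M\geq0$ has trace $c_2\int\omega_k\rho$. The $q$th diagonal $2\times2$ block of $TT^*$ has trace $\rho(x_q)$. The operators $TT^*$ and $T^*T$ have the same nonzero eigenvalues. Therefore
\[
\sum_{q\in\mathcal Q_k}\big(\rho(x_q)-2c_2\lambda\big)_+\leq\Tr(TT^*-c_2\lambda)_+=\Tr(T^*T-c_2\lambda)_+\leq c_2\int\omega_k\rho .
\]
Sum over $k$ and use the second part of \eqref{step2}. The result is
\[
\int_{F\cap N_R}(\rho-2c_2\lambda)_+\leq C\int_\Omega\rho_\lambda .
\]
Let $\CV$ exhaust $\CV(\lambda)$, and apply the monotone convergence theorem.
\end{proof}

The proof uses only \eqref{powers} and the field on $N_{3R+4}$. It therefore also applies on a flat torus in which this ball is embedded.

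\subsection{The estimate with a coherence length}

\begin{proof}[Proof of Theorem \ref{density}(i)]
Put $b=|B(x)|$. Since $\rho_\lambda$ increases with $\lambda$, it is enough to prove $\rho_\lambda(x)\leq C(\lambda^3+b\lambda)$ for $\lambda\geq L^{-1}$.

If $b\leq2^{10}\lambda^2$, take $(4\lambda)^{-1}$ as the unit of length. By \eqref{coh}, the rescaled field is bounded by $81$ on the ball of radius $4$. Lemma \ref{mean}, \eqref{powers} and \eqref{HS} give $\rho_\lambda(x)\leq C\lambda^3$.

If $b>2^{10}\lambda^2$, take $b^{-1/2}$ as the unit, with origin at $x$, and let $e=B(x)/b$. The rescaled field is within $\frac12$ of $e$ on the ball of radius $L\sqrt b>32$. Apply Proposition \ref{holes} with $F=\BR^3$, $R=L\sqrt b/8$ and spectral parameter $8\lambda/\sqrt b$. Its right side vanishes. In the original units, $\rho_\lambda\leq8c_1b\lambda$ almost everywhere near $x$. This also holds at $x$, because $\rho_\lambda$ is lower semicontinuous.
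\end{proof}

\subsection{The estimate with one derivative}
Let $m(x)$ be the supremum over $s>0$ of the average of $|\nabla B|$ on $N_s(x)$. This function is lower semicontinuous, and $\|m\|_p\leq C_p\|\nabla B\|_p$ for $p>1$ by the maximal theorem \cite[Chapter I, \S1]{St}. Integration along rays gives
\begin{equation}\label{poinc}
\frac1{|N_s(x)|}\int_{N_s(x)}|B-B(x)|\leq s\,m(x).
\end{equation}
Averaging over $N_s(x)\subset N_{2s}(y)$, with $s=|x-y|$, yields the well-known inequality (see \cite{H})
\begin{equation}\label{haj}
|B(x)-B(y)|\leq16\,|x-y|\,\big(m(x)+m(y)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{density}(ii)]
(\emph{Step 1: the definition of $G$})\; Fix a universal $\delta\in(0,\frac1{200}]$ with $5|N_4|\delta\leq\epsilon_1$. By \eqref{poinc}, in any units,
\begin{equation}\label{small}
m(x)\leq\delta\quad\Longrightarrow\quad\big\||B-B(x)|\big\|_{W^{1,1}(N_4(x))}\leq\epsilon_1 .
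\end{equation}
Let $c_3\geq2c_1+1$ be a universal constant, to be fixed in Step 2. For $\tau\in2^{\BZ}$, define
\[
\lambda_\tau(x)=\min\Big\{\tau^{1/3},\frac{\tau}{|B(x)|}\Big\},\qquad
E_\tau=\{x:\rho_{\lambda_\tau(x)}(x)>c_3\tau\},\qquad
F_\tau=\{m\leq\delta\tau\}.
\]
Let $G(x)=\sup\{\tau:x\in E_\tau\}$, with $\sup\emptyset=0$.

Suppose that $G(x)<\infty$ and $\lambda>0$. Let $\tau$ be the smallest power of $2$ that exceeds $\lambda^3+|B(x)|\lambda+G(x)$. Then $\lambda\leq\lambda_\tau(x)$ and $x\notin E_\tau$, so $\rho_\lambda(x)\leq c_3\tau$. Hence \eqref{dens} holds with $c=2c_3$. It remains to bound $\|G\|_p$. Steps 2 to 4 prove that
\begin{equation}\label{level}
\tau|E_\tau|\leq C\int_{\{m>\delta\tau\}}(m+G).
\end{equation}

\smallskip
(\emph{Step 2: points with a weak field})\; Suppose that $x\in F_\tau$ and $|B(x)|\leq4\tau^{2/3}$. Take $\tau^{-1/3}$ as the unit of length. By \eqref{small}, Lemma \ref{mean} applies with $K=4$. With \eqref{powers} and \eqref{HS}, it gives $\rho_{\tau^{1/3}}(x)\leq C\tau$. Choose $c_3$ at least as large as this constant. Then $x\notin E_\tau$.

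\smallskip
(\emph{Step 3: points with a strong field})\; Let $X=\{x\in F_\tau:|B(x)|>4\tau^{2/3}\}$. Fix $x_0\in X$, and put $b=|B(x_0)|$ and $L=b/\tau$. By \eqref{haj},
\[
|B(x)-B(x_0)|\leq96\,\delta b\leq b/2\qquad\text{for }x\in F_\tau\cap N_{3L}(x_0).
\]
Take $b^{-1/2}$ as the unit, with origin at $x_0$. Then $L$ becomes $R=b^{3/2}/\tau>8$, and the rescaled $m$ is at most $\delta$ on $F_\tau$. By \eqref{small}, hypothesis \eqref{hyp} holds with $e=B(x_0)/b$ and $U_x=|B-B(x)|$. Apply Proposition \ref{holes} with spectral parameter $2/R$. In the original units, it says that
\begin{equation}\label{local}
\int_{F_\tau\cap N_L(x_0)}\big(\rho_{2/L}-2c_1\tau\big)_+\leq c_1\int_{N_{2L}(x_0)\setminus F_\tau}\rho_{2/L}.
\end{equation}

On $F_\tau\cap N_L(x_0)$ we have $|B|\geq b/2$, and so $\lambda_\tau\leq2/L$. Thus the left integrand is at least $\tau$ at points of $E_\tau$.

On $N_{2L}(x_0)\setminus F_\tau$ we have $\tau<m/\delta$. There, \eqref{haj} gives $|B|/L\leq\tau+32(m+\delta\tau)\leq Cm$. Also $L^{-3}\leq\tau$. By Step 1, the right integrand is at most $C(m+G)$. Hence
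\begin{equation}\label{oneball}
\tau\,|E_\tau\cap F_\tau\cap N_L(x_0)|\leq C\int_{N_{2L}(x_0)\setminus F_\tau}(m+G).
\end{equation}

\smallskip
(\emph{Step 4: a covering})\; By \eqref{haj}, the function $L(x)=|B(x)|/\tau$ is $32\delta$-Lipschitz on $X$. If $x,y\in X$ and $N_{2L(x)}(x)$ meets $N_{2L(y)}(y)$, then $L(x)/L(y)\in[\frac12,2]$.

Choose a maximal family of points $x_i\in X$ for which the balls $N_{L(x_i)/4}(x_i)$ are disjoint. By maximality and the preceding comparison, the balls $N_{L(x_i)}(x_i)$ cover $X$. By a volume count, the balls $N_{2L(x_i)}(x_i)$ have bounded overlap. Summing \eqref{oneball} over them bounds $\tau|E_\tau\cap F_\tau|$ by the right side of \eqref{level}. The same bound is clear for $\tau|\BR^3\setminus F_\tau|$. This proves \eqref{level}.

\smallskip
(\emph{Step 5: sum over the levels})\; This step follows the pattern of Garsia's lemma in martingale theory \cite{G}. If $\delta\tau\geq\|\nabla B\|_\infty$, then $|E_\tau|=0$ by \eqref{level}. Hence $\|G\|_\infty\leq\delta^{-1}\|\nabla B\|_\infty$, which is the case $p=\infty$.

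Let $p<\infty$. The sets $\{m>\delta\tau\}$ have finite measure, and $m+G$ is essentially bounded. So each $E_\tau$ has finite measure. Fix $\tau_0\in2^{\BZ}$, and put
\[
Z=\sum_{\tau\geq\tau_0}\tau^p|E_\tau|<\infty,\qquad G_0=G\,\mathbf 1_{\{G\geq\tau_0\}}.
\]
Then $\|G_0\|_p^p\leq Z$. For $\tau\geq\tau_0$, we have $G\leq G_0+m/\delta$ on $\{m>\delta\tau\}$. Multiply \eqref{level} by $\tau^{p-1}$ and sum the geometric series, which converges because $p>1$:
\[
Z\leq C_p\int m^{p-1}(m+G_0)\leq C_p\|m\|_p^p+C_p\|m\|_p^{p-1}Z^{1/p}.
\]
Since $Z$ is finite, $Z\leq C_p\|m\|_p^p$. Let $\tau_0\to0$ and apply the maximal theorem.
\end{proof}

\section{The Spectral Flow and the Semiclassical Limit}\label{sec_scl}

This section proves Theorem C. Define
\begin{gather*}
\Sigma(W)=\frac{h^3S_h(r,W)}{1+\mu},\qquad
\Sigma_0(W)=\frac1{1+\mu}\int\CP(\mu|B|,W),\\
\Theta(W)=\frac1{1+\mu}\int\big(|W|^{5/2}+\mu|B||W|^{3/2}\big).
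\end{gather*}
It suffices to show that $\Sigma(V)-\Sigma_0(V)\to0$ along every sequence of pairs $(h,r)$ for which $h\to0$, and $\mu$ either stays bounded or tends to infinity. Fix such a sequence. Limits, and the phrase ``for small $h$'', refer to it.

Call $W$ \emph{admissible} if it satisfies the same hypotheses of Theorem C as $V$. Then
\begin{equation}\label{apriori}
\Sigma(W)\leq C\,\Theta(W)+O(h),
\end{equation}
where $C$ is universal. In case (a), this follows from Theorem B(i), because $h^3r/(1+\mu)\leq h$. In case (b), one fixed $L$ is a coherence length of $rB$ on $\supp W$ for every $r$, and Theorem B(ii) applies.

\subsection{Counting eigenvalues on a torus}
Vafa and Witten \cite{VW} used loops of connections to force small eigenvalues. Combined with a slope estimate, as in \cite{Ts}, such a loop gives their number.

\begin{prop}\label{torus}
Let $\Lambda\geq1$ and $0<\delta\leq\frac1{100}$. Let $\hat D$ be the Dirac operator on a flat cubical torus of side $T\geq\delta^{-2}$, twisted by a smooth unitary connection on a line bundle. Suppose that its field $\hat B$ has mean $be$, where $|e|=1$, and that
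\[
|\hat B-be|\leq\delta b,\qquad b\geq6(\Lambda+2)^2/\delta .
\]
For $0\leq\lambda\leq\Lambda$, the number of eigenvalues of $\hat D$ in $[-\lambda,\lambda]$ differs from $T^3b\lambda/(2\pi^2)$ by at most $C_\Lambda\delta bT^3$.
\end{prop}

\begin{proof}
Choose $k\in\frac{2\pi}T\BZ^3$ with $|k-\delta e|\leq6\delta^2$. Consider the operators $\hat D+t\,\sigma\cdot k$ for $0\leq t\leq1$. They all have the field $\hat B$. List their eigenvalues with multiplicity as $\nu_i(t)$, $i\in\BZ$, nondecreasing in $i$ and continuous in $t$.

The two endpoint operators are conjugate by $e^{ik\cdot x}$. Thus $\nu_i(1)=\nu_{i+f}(0)$, where the integer $f$ is the spectral flow. By \cite[\S7]{APS}, $f$ equals, up to sign, the index of the associated twisted Dirac operator on the four-torus. The index theorem gives
\begin{equation}\label{sf}
|f|=\frac1{4\pi^2}\Big|\int k\cdot\hat B\Big|=\frac{T^3b\delta}{4\pi^2}\big(1+O(\delta)\big);
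\end{equation}
compare \cite[(1.2)]{Ts}.

Each $\nu_i$ is piecewise analytic, and $\nu_i'(t)=\int j(\psi)\cdot k$ for a unit eigensection $\psi$. In particular, $|\nu_i'|\leq|k|\leq2\delta$. If $|\nu_i(0)|\leq\Lambda+1$, then $|\nu_i(t)|\leq\Lambda+2$ for all $t$. Lemma \ref{polar} then gives
\[
1\geq\int j(\psi)\cdot e\geq1-2\delta^2-\tfrac12\delta\geq1-\delta .
\]
Hence $|\nu_i'(t)-\delta|\leq7\delta^2$, and
\[
|\nu_{i+f}(0)-\nu_i(0)-\delta|\leq7\delta^2\qquad\text{whenever }|\nu_i(0)|\leq\Lambda+1 .
\]

By \eqref{sf}, $f\neq0$. The eigenvalues $\nu_i(0)$ with $i$ in one residue class modulo $|f|$ form a monotone sequence, unbounded in both directions. Its steps are at most $2\delta$, and they are $\delta(1+O(\delta))$ within $[-\Lambda-1,\Lambda+1]$. So it has $2\lambda/\delta+O_\Lambda(1)$ terms in $[-\lambda,\lambda]$. Multiply by the number $|f|$ of residue classes.
\end{proof}

\subsection{Local models}
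Take $h$ as the unit of length. Then $h^2D_{rA}^2-V$ becomes $\CD^2-V(h\,\cdot)$, where $\CD$ is a Dirac operator with field $\mu B(h\,\cdot)$.

Fix $0<\delta\leq\frac1{100}$, and put $R=\delta^{-2}$. Choose smooth functions $\chi_y\geq0$, indexed by $y\in R\BZ^3$, that are translates of each other and satisfy
\[
\sum_y\chi_y^2=1,\qquad|\nabla\chi_y|\leq C\delta .
\]
We require $\chi_y$ to equal $1$ on the cube of side $(1-\delta)R$ about $y$, and to be supported in the concentric cube $Q_y$ of side $(1+\delta)R$. Note that $\int\chi_y^2=R^3$.

Fix $\Lambda\geq1$ and a compact set $K$. If $\mu\to\infty$, assume that $B$ has no zero on $K$. From now on, constants may depend on $B$, $V$, $K$, $\Lambda$ and the chosen sequence, but not on $\delta$, $h$ or $y$.

\begin{lem}\label{model}
For small $h$ and every lattice point $y$ with $hy\in K$, there is a smooth Dirac operator $\hat D_y$, on $\BR^3$ or on a flat torus containing $Q_y$, with the following properties. Here $\hat\rho_\lambda$ is its spectral density and $0\leq\lambda\leq\Lambda$.
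\begin{enumerate}
\item[(i)] On $Q_y$, after a $C^1$ gauge transformation, $\CD-\hat D_y$ is multiplication by a matrix of norm at most $\delta$.
\item[(ii)] $\hat\rho_\lambda\leq C(1+\mu)$.
\item[(iii)] $\big|\int\chi_y^2\hat\rho_\lambda-R^3n(\mu|B(hy)|,\lambda)\big|\leq C\delta(1+\mu)R^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B_0$ be a constant vector. In the radial gauge about $y$, the potential of $\CD$ at $y+\xi$ is $\frac12B_0\times\xi+a(\xi)$, where
\[
a(\xi)=\int_0^1t\,\big(\mu B(hy+ht\xi)-B_0\big)\times\xi\,\dd t .
\]
The gauge transformation is $C^1$ because both potentials are continuous.

If $\mu$ is bounded, take $B_0=\mu B(hy)$. Then $a=o(1)$ on $Q_y$, uniformly in $y$, since $B$ is uniformly continuous near $K$. Let $\hat D_y$ be the operator on $\BR^3$ with constant field $B_0$. Its spectral density is $n(|B_0|,\lambda)$, and the three properties follow.

If $\mu\to\infty$, put $T=(1+2\delta)R$. Let $B_0=be$ be a point of $2\pi T^{-2}\BZ^3$ nearest to $\mu B(hy)$. Then $b=\mu|B(hy)|+O(1)$ is comparable to $\mu$. The fluxes of $B_0$ lie in $2\pi\BZ$, so it is the field of a connection on a line bundle over the torus of side $T$.

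On the cube of side $2R$ about $y$, we have $|a|+|\curl a|=o(\mu)$, uniformly in $y$. Mollify $a$ so finely that it changes by at most $\delta$ on $Q_y$. Then multiply it by a fixed cut-off function that equals $1$ on $Q_y$ and is supported in the open cube of side $T$. Add the result to the connection on the torus, and let $\hat D_y$ be the resulting operator.

Property (i) holds by construction. The field of $\hat D_y$ has mean $B_0$ and differs from $B_0$ by $o(b)$. Theorem \ref{density}(i), with $L=1$, gives (ii). It follows that $\int(1-\chi_y^2)\hat\rho_\lambda\leq C\delta\mu R^3$. For small $h$, we have $n(\mu|B(hy)|,\lambda)=\mu|B(hy)|\lambda/(2\pi^2)$. Proposition \ref{torus} now gives (iii).
\end{proof}

Integrating (iii) with respect to $\lambda^2$ shows that, for real $v\leq\Lambda^2$,
\begin{equation}\label{trace}
\Tr\big(\chi_y(v-\hat D_y^2)_+\chi_y\big)=R^3\,\CP(\mu|B(hy)|,v)+O\big(\delta(1+\mu)R^3\big).
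\end{equation}

\subsection{Continuous potentials}
The local models are combined by the usual localization and trial state arguments; compare \cite{LSY}.

\begin{prop}\label{cont}
Let $V$ be admissible, continuous and compactly supported. If $\mu\to\infty$, assume also that $B$ has no zero on $\supp V$. Then $\Sigma(V)-\Sigma_0(V)\to0$.
\end{prop}

\begin{proof}
Take $\Lambda^2=2\sup|V|+1$. Let $K$ be a compact neighborhood of $\supp V$, so small that $\mathbf 1_K$ is admissible and Lemma \ref{model} applies. Let $Y$ be the set of $y$ for which $hQ_y$ meets $\supp V$, and put $v_y=V(hy)$. For small $h$ and $y\in Y$, we have $hQ_y\subset K$ and $|V(h\,\cdot)-v_y|\leq\delta$ on $Q_y$. Also $h^3R^3\,\#Y\leq C$.

The functions $(1+\mu)^{-1}\CP(\mu|B|,V)$ are equicontinuous. For bounded $\mu$, this follows from the continuity of $\CP$. For $\mu\to\infty$, they eventually equal $\frac{\mu}{3\pi^2(1+\mu)}|B|V_+^{3/2}$. Their Riemann sums therefore satisfy
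\begin{equation}\label{riemann}
\frac{h^3R^3}{1+\mu}\sum_{y\in Y}\CP(\mu|B(hy)|,v_y)=\Sigma_0(V)+o(1).
\end{equation}

\smallskip
(\emph{Step 1: the upper bound})\; By Lemma \ref{model}(i) and the bound on $\nabla\chi_y$,
\[
\|\hat D_y(\chi_yu)\|\leq\|\chi_y\CD u\|+C\delta\|u\|_{L^2(Q_y)} .
\]
Hence $\|\chi_y\CD u\|^2\geq(1-\delta)\|\hat D_y(\chi_yu)\|^2-C\delta\|u\|_{L^2(Q_y)}^2$. Summing over $Y$, we obtain
\begin{align*}
\int V(h\,\cdot)|u|^2-\|\CD u\|^2\leq{}&\sum_{y\in Y}\Big(v_y\|\chi_yu\|^2-(1-\delta)^2\|\hat D_y(\chi_yu)\|^2\Big)\\
&+\delta\Big(C\int_{K/h}|u|^2-\|\CD u\|^2\Big).
\end{align*}
Now sum over an orthonormal family. This gives
\[
S_h(r,V)\leq\sum_{y\in Y}\Tr\Big(\chi_y\big((1-\delta)^{-2}v_y-\hat D_y^2\big)_+\chi_y\Big)+\delta\,S_h(r,C\mathbf 1_K).
\]
Replacing $v_y$ by $(1-\delta)^{-2}v_y$ changes $\CP$ by $O(\delta(1+\mu))$. So \eqref{apriori}, \eqref{trace} and \eqref{riemann} yield $\Sigma(V)\leq\Sigma_0(V)+C\delta+o(1)$.

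\smallskip
(\emph{Step 2: the lower bound})\; Let $P_y$ be the spectral projection of $\hat D_y^2$ for $(-\infty,v_y]$. Using the gauges of Lemma \ref{model}, define $\gamma=\sum_{y\in Y}\chi_yP_y\chi_y$. This operator has finite trace, and $0\leq\gamma\leq1$. The variational principle gives
\[
S_h(r,V)\geq\Tr\big(V(h\,\cdot)\gamma\big)-\sum_{y\in Y}\|\CD\chi_yP_y\|_{\rm HS}^2 .
\]
By Lemma \ref{model}(i) and (ii),
\[
\|\CD\chi_yP_y\|_{\rm HS}\leq\|\chi_y\hat D_yP_y\|_{\rm HS}+C\delta\|\mathbf 1_{Q_y}P_y\|_{\rm HS},\qquad
\|\mathbf 1_{Q_y}P_y\|_{\rm HS}^2\leq C(1+\mu)R^3 .
\]
Since $\|\hat D_yP_y\|\leq\Lambda$, the contribution of $y$ is at least
\[
v_y\|\chi_yP_y\|_{\rm HS}^2-\|\chi_y\hat D_yP_y\|_{\rm HS}^2-C\delta(1+\mu)R^3 .
\]
The first two terms add up to $\Tr(\chi_y(v_y-\hat D_y^2)_+\chi_y)$. By \eqref{trace} and \eqref{riemann}, $\Sigma(V)\geq\Sigma_0(V)-C\delta+o(1)$. As $\delta$ is arbitrary, the proposition follows.
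\end{proof}

\subsection{General potentials}

\begin{proof}[Proof of Theorem C]
Let $0<\delta<\frac12$. We first choose $V_1$ satisfying the hypotheses of Proposition \ref{cont}, such that $W=|V-V_1|$ is admissible and
\[
\limsup\Theta(W/\delta)\leq1 .
\]
If $\mu$ is bounded, approximate $V$ by continuous, compactly supported functions in $L^{5/2}(\dd x)\cap L^{3/2}(|B|\dd x)$. In case (b), keep their supports in $\{B\neq0\}$. If $\mu\to\infty$, the first term of $\Theta$ tends to zero. It then suffices to use the density of $C_c(\{B\neq0\})$ in $L^{3/2}(|B|\dd x)$.

By \eqref{defS}, the functional $\Sigma$ is nonnegative, increasing and convex. We have $V\leq V_1+W$ and $(1-\delta)V_1\leq(1-\delta)V+W$. Hence
\[
\Sigma\big((1-\delta)V_1\big)-\delta\,\Sigma(W/\delta)\leq\Sigma(V)\leq\Sigma\big((1-\delta)^{-1}V_1\big)+\delta\,\Sigma(W/\delta).
\]
By \eqref{apriori}, $\limsup\Sigma(W/\delta)$ is bounded by a universal constant. Proposition \ref{cont} applies to $V_\pm=(1-\delta)^{\pm1}V_1$, and so
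\[
\limsup|\Sigma(V)-\Sigma_0(V)|\leq C\delta+\max_\pm\,\limsup|\Sigma_0(V_\pm)-\Sigma_0(V)| .
\]
The quantity $\Theta(V)$ is bounded, and $\limsup\Theta(V-V_\pm)\to0$ as $\delta\to0$. Moreover, $0\leq\partial_v\CP(b,v)\leq C(|v|^{3/2}+b|v|^{1/2})$. By H\"older's inequality, the last term of the display tends to zero with $\delta$. This proves \eqref{scl}.
\end{proof}

\end{document}
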